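\documentclass[a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{subroutine}[theorem]{Subroutine}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rpp}{\mathbb{R}_{>0}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ball}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}

\title{Solving Convex Programs in Quasi-Polynomial Time\\
with Doubly Logarithmic Dependence on Range and Accuracy}
\author{Claude}
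\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The running time bounds of interior point and cutting-plane methods grow linearly in $\log(R/\varepsilon)$, where $R$ bounds the numbers involved and $\varepsilon$ is the accuracy. For linear programs, this dependence has recently been removed. For nonlinear programs, exact answers require $R/\varepsilon$ to be doubly exponential, and the bounds become exponential.

We give a deterministic algorithm that uses $(N\log\log(R/\varepsilon))^{O(\log N)}$ arithmetic operations, where $N$ is the number of variables and constraints. It applies to convex programs that satisfy the classical condition of compatibility with the logarithmic barrier, including exponential cone, power cone and second-order cone programs. In particular, the feasibility of a rational geometric or second-order cone program of encoding length $L$ can be decided exactly in $2^{O(\log^2L)}$ arithmetic operations. The main tool is a cutting-plane method for arbitrary convex sets whose running time is quasi-polynomial in the dimension and in the floating-point length of a robust solution.
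\end{abstract}

\section{Introduction}

This paper studies convex programs of the form
\begin{equation}\label{CP}\tag{CP}
\min\ f_0(x)\quad\text{s.t.}\quad f_i(x)\le 0\ \ (i\in[m]),\qquad x\in[2^{-D},2^{D}]^n,
\end{equation}
where $f_0,\ldots,f_m\colon\Rpp^n\to\R$ are convex. The task is to solve \eqref{CP} to additive accuracy $2^{-D}$. We ask how the number of arithmetic operations has to depend on $D$.

The standard bounds for the ellipsoid method \cite{GLS} and for interior point methods (IPMs) \cite{NN} are polynomial in $n$, $m$ and $D$. For a linear program of encoding length $L$, a value $D=\poly(L)$ is enough to recover an exact solution. Smale's ninth problem \cite{Smale} asks for a linear programming algorithm with no dependence on the numbers at all.

\paragraph{Removing the dependence for linear programs.}
Vavasis and Ye \cite{VY} showed that an IPM can cross a long straight part of the central path in a few steps. The IPM of Allamigeon, Dadush, Loho, Natura and V\'egh \cite{ADLNV} has an iteration bound governed by the number of such parts, the straight line complexity. Dadush, Koh, Natura, Olver and V\'egh \cite{DKNOV}, whose paper is our starting point, supplied the initialization and rounding that turn bounds on this quantity into strongly polynomial algorithms. In general the central path can have exponentially many parts \cite{ABGJ}. OpenAI \cite{OpenAI-LP} recently settled Smale's problem by searching for a good diagonal scaling instead of following the path. Li, Tang and Fang \cite{LTF} improved the running time.

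\paragraph{Nonlinear programs and exact feasibility.}
For nonlinear programs, the dependence on $D$ is a more serious obstacle. The system $x_1\ge2$, $x_{i+1}\ge x_i^2$ has only doubly exponentially large solutions. Similarly, an infeasible system may be doubly exponentially close to a feasible one. Deciding feasibility therefore calls for $D=2^{\poly(L)}$, which makes the bounds above exponential. Reducing to linear programming by polyhedral approximation does not help, since the approximation of a single second-order cone in \cite{BN} has size proportional to $D$.

Newton's method needs only $O(\log D)$ steps once it is close to a well-conditioned solution. Tiwari \cite{Tiwari} used this to compare sums of square roots in polynomially many arithmetic operations. For general geometric programs or second-order cone programs, we know of no published operation count below the exponential one given by real algebraic geometry \cite{BPR}. Meiburg \cite{Meiburg} places the existential theory of the reals, and hence these problems, in the counting hierarchy, but this does not give a subexponential algorithm.

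\paragraph{Searching on the logarithmic scale.}
The binary exponents of a solution to \eqref{CP} take only $O(n\log D)$ bits, so it is natural to search for them first. Searches of this kind have been studied for fixed points of $\ell_\infty$-contractions. Chen, Li and Yannakakis \cite{CLY} showed that polynomially many queries suffice. Quasi-polynomial running times were obtained by OpenAI \cite{OpenAI-MPG} for mean-payoff games and by Soleymani and Farina \cite{SF} in general. The method of \cite{OpenAI-LP} gives polynomial time, as Fearnley \cite{Fearnley} explains.

In these problems, a query returns a direction for every coordinate, and the direction is correct wherever the error is largest. A separating hyperplane gives less. It identifies one coordinate that is not the most underestimated, and it may say nothing about the others.

\paragraph{Summary of contributions.}
Our algorithm has two components.
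\begin{enumerate}[label=(\arabic*)]
\item \emph{A cutting-plane method on the logarithmic scale.} Separating hyperplanes suffice to find the binary exponents in quasi-polynomial time; see Theorem~\ref{thm:cut}.
\item \emph{A local step.} Given any guess of the magnitudes of the variables and multipliers, $\poly(n,m,\log D)$ Newton steps either solve the program or produce a hyperplane that refutes the guess; see Proposition~\ref{prop:local}.
\end{enumerate}

\subsection{Computational model}
We work in the \emph{real RAM} model, and count the operations $+,-,\times,/$ and comparisons. Computations on discrete data are charged by their bit operations. The functions $f_i$ are accessed through their values, gradients and Hessians. The number $2^k$ can be formed in $O(\log|k|)$ operations by repeated squaring.

The problem \textsc{PosSLP} asks whether a given division-free straight-line program computes a positive integer. A Turing machine with a \textsc{PosSLP} oracle can simulate a real RAM on rational input with polynomial overhead \cite{ABKM}.

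\subsection{Compatibility with the logarithmic barrier}
We write $x\circ y$ and $x/y$ for entrywise products and quotients, and $\|\cdot\|$ for the Euclidean norm and the associated operator norm. We use the smoothness condition from the classical analysis of IPMs for structured convex programs \cite{NN,HJRT}.

\begin{definition}\label{def:compatible}
A convex $C^3$ function $f\colon\Rpp^n\to\R$ is \emph{$\beta$-compatible} if
\[
|f'''(x)[h,h,h]|\le\beta\,\|h/x\|\,f''(x)[h,h]\qquad\forall x\in\Rpp^n,\ h\in\R^n.
\]
It is \emph{$D$-bounded} if $|f|$, $\|f'\|$ and $\|f''\|$ are at most $2^{D\Delta}$ on $[2^{-\Delta},2^\Delta]^n$ for every $\Delta\ge1$.
\end{definition}

Nonnegative combinations of $\beta$-compatible functions are $\beta$-compatible. By Lemma~\ref{lem:examples}, affine functions and the functions
\[
b^2/a,\qquad -a^{\alpha}b^{1-\alpha}\ \ (0<\alpha<1),\qquad a\ln(a/b),\qquad -\ln a,\qquad -\ln\det\Big(\sum_jx_jA_j\Big)\ \ (A_j\succeq0)
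\]
are $7$-compatible. The class thus contains second-order cone, power cone and exponential cone programs, and with them geometric programs and entropy maximization.

\subsection{Our contributions}
Throughout, $\beta\ge1$ and $D\ge2$ are given integers, all dimensions are at least $2$, and all algorithms are deterministic. Our main result replaces $D$ by $\log D$ in the running time.

\begin{theorem}\label{thm:main}
Let $N=n+m$ and $D\ge N$. Let $f_0,\ldots,f_m$ be $\beta$-compatible and $D$-bounded. There is an algorithm that computes a point $x\in\Rpp^n$ using
\[
\big(N\log(\beta D)\big)^{O(\log N)}
\]
operations and evaluations. If \eqref{CP} is feasible with optimum value $v^\star$, then
\[
f_0(x)\le v^\star+2^{-D},\qquad f_i(x)\le2^{-D}\ \ (i\in[m]),\qquad x_j\le2^D+2^{-D}\ \ (j\in[n]).
\]
The function values are needed only up to an additive error $2^{-K}$, and only at points of $[2^{-K},2^K]^n$, for some $K=\poly(D,\log\beta)$.
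\end{theorem}

The theorem assumes neither strict feasibility, nor strict complementarity, nor nondegeneracy. Since it allows $D$ to be exponential, it yields exact decision procedures.

\begin{theorem}\label{thm:exact}
For rational input of encoding length $L$, each of the following can be decided exactly in $2^{O(\log^2L)}$ real RAM operations, and hence in time $2^{O(\log^2L)}$ with a \textup{\textsc{PosSLP}} oracle.
\begin{enumerate}[label=(\roman*)]
\item \emph{Geometric programming:} is there $w\in\Rpp^n$ with $\sum_kc_{ik}\prod_jw_j^{a_{ikj}}\le1$ for all $i$? Here $c_{ik}>0$, and the exponents $a_{ikj}$ are rationals encoded in binary.
\item \emph{Second-order cone programming:} is there $x\in\R^n$ with $\|A_ix+b_i\|\le\pr{c_i}{x}+d_i$ for all $i$?
\end{enumerate}
\end{theorem}

The appearance of \textsc{PosSLP} is to be expected. It reduces to semidefinite feasibility \cite{TV}. It also reduces to bounding the termination probability of a recursive Markov chain \cite{EY}, a question that can be written as a geometric program.

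Our third result is the search procedure. It does not use smoothness, and it applies to any convex set.

\begin{theorem}\label{thm:cut}
Let $\mathcal K\subseteq\R^n$ be a convex set given by a separation oracle, and let $\varepsilon\in(0,1]$. Suppose that $\mathcal K$ contains the box $\{z:|z_i-z_i^\star|\le\varepsilon|z_i^\star|\ \forall i\}$ for an unknown $z^\star$ with $2^{-D}\le|z^\star_i|\le2^D$ for all $i$. Then a point of $\mathcal K$ can be found using $(n\log D)^{O(\log n)}\log(2/\varepsilon)$ operations and oracle calls.
\end{theorem}

In this setting, the usual bound for the ellipsoid method is $O(n^2(D+\log(n/\varepsilon)))$ calls.

Our results have two limitations. First, the bounds are quasi-polynomial, and we do not obtain polynomial ones. The only superpolynomial component is the combinatorial search in Theorem~\ref{thm:index}. Second, general semidefinite programs are not covered by Theorems~\ref{thm:main} and~\ref{thm:exact}. Theorem~\ref{thm:cut} applies to them only when the feasible set contains a box of the stated kind.

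\subsubsection{The search for the exponents}
Let $y\in\Z^N$ be the vector of unknown exponents, and let $p$ be a guess. Order the coordinates by the errors $y_i-p_i$. Separating hyperplanes yield a coordinate that is not first in this order. We show how to turn a procedure that avoids the first $k$ places into one that avoids the first $9k/8$ places, at the cost of polynomially many calls. After $O(\log N)$ such steps there is no coordinate left to return, so the oracle must have accepted a query.

For one step, we run a learner for each coordinate $j$. The learner can receive only polynomially many corrections if $j$ is among the first $9k/8$. We query the entrywise maximum of all the proposals. Every answer is then a valid correction for one of the learners, and we return the coordinate whose learner exceeds its bound.

The learner itself is adapted from the markets of \cite{OpenAI-LP}, as described in \cite{LTF}. From there we take the experts that guess a few coordinates, the potential given by a maximum minus a multiple of a sum, and the choice of a query that minimizes the weighted potential. Recursions of logarithmic depth also appear in \cite{OpenAI-LP,SF}. What we add is the amplification by rank and the way the learners are combined, which make one coordinate per query sufficient. No result of those papers is used in our proofs.

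\subsubsection{The local step}
We write the optimality conditions as $T(z)=0$ for a monotone map $T$. Given a guess $u$, we add a proximal term centered at $u$, and follow the solution as the weight of this term decreases. If the solution leaves a small ball around $u$, monotonicity gives a separating hyperplane. Otherwise we reach an accurate solution.

The weight has to be halved $\poly(D)$ times. We show that the path is almost constant except near $O(N)$ of these halvings, so the stretches in between can be crossed with geometrically growing steps. This is a nonlinear counterpart of the counting of crossover events in \cite{VY} and of singular values in \cite{ADLNV}. The count is polynomial because the path is confined to a small ball.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects background. Section~\ref{sec:search} proves Theorem~\ref{thm:cut}, and Section~\ref{sec:local} analyzes the local step. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorem~\ref{thm:exact} in Section~\ref{sec:exact}.

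\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We let $[n]=\{1,\ldots,n\}$. The all-ones vector is $\1$, the $i$th unit vector is $\chi_i$, and $\|\cdot\|_F$ is the Frobenius norm. For a vector $p$, the expressions $2^p$ and $|p|$ are understood entrywise.

\paragraph{Two standard algorithms.}
The method of simplices \cite{YL} is a variant of the ellipsoid method that uses only rational operations. Its volume argument gives the following.

\begin{fact}\label{fact:simplices}
Given a box $C\subseteq[0,1]^N$ and $\varepsilon\in(0,1)$, there is a procedure that repeatedly proposes a point $x\in C$ and receives a nonzero vector $a$. It gives up after at most $\poly(N)\log(2/\varepsilon)$ proposals and operations. When it gives up, no cube of side $\varepsilon$ in $C$ is contained in all the halfspaces $\{x':\pr{a}{x'}\le\pr{a}{x}\}$.
\end{fact}

A function on $\Z^N$ is \emph{L-convex} if it is submodular with respect to entrywise maxima and minima, and changes by a constant when $\1$ is added to its argument. Fixing one coordinate to $0$ gives an \emph{L$^\natural$-convex} function.

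\begin{fact}[{\cite[Section 10.3]{Murota}}]\label{fact:Lconvex}
An L$^\natural$-convex function can be minimized over $\{0,\ldots,Z\}^N$ using $\poly(N,\log Z)$ operations and function evaluations. For rational function values of polynomial length, the algorithm runs in polynomial time.
\end{fact}

\subsection{Compatible functions and maps}

\begin{lemma}\label{lem:examples}
\begin{enumerate}[label=(\roman*)]
\item Let $g\colon\Rpp\to\R$ be a convex $C^3$ function with $|\theta g'''(\theta)|\le\gamma g''(\theta)$ for all $\theta$. Then $f(a,b)=a\,g(b/a)$ is $(2\gamma+3)$-compatible.
\item If $A_j\succeq0$ and $\sum_jA_j\succ0$, then $f(x)=-\ln\det(\sum_jx_jA_j)$ is $2$-compatible.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), put $\theta=b/a$ and $\omega=h_b-\theta h_a$. Then $f''[h,h]=g''(\theta)\omega^2/a$, and
\[
f'''[h,h,h]=\Big(\theta g'''(\theta)\Big(\frac{h_b}{b}-\frac{h_a}{a}\Big)-3g''(\theta)\frac{h_a}{a}\Big)\frac{\omega^2}{a}.
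\]
For (ii), put $A(x)=\sum_jx_jA_j$ and $W=A(x)^{-1/2}A(h)A(x)^{-1/2}$. Then $f''[h,h]=\tr W^2$ and $f'''[h,h,h]=-2\tr W^3$. Moreover, $\|W\|\le\|h/x\|_\infty$.
\end{proof}

We also need a version of compatibility for maps, in the spirit of \cite[Chapter 7]{NN}. A $C^2$ map $T\colon\Rpp^N\to\R^N$ is \emph{monotone} if $\pr{h}{T'(z)h}\ge0$ for all $z$ and $h$. Equivalently, $\pr{T(z)-T(\bar z)}{z-\bar z}\ge0$ for all $z,\bar z$. For such a map and $M>0$, define the Euclidean norm
\[
\|h\|_{z,M}^2=\|h/z\|^2+\frac1M\pr{h}{T'(z)h}.
\]

\begin{definition}\label{def:map}
A monotone map $T$ is \emph{$\beta$-compatible} if for all $z\in\Rpp^N$, $M>0$ and $h,k,l\in\R^N$,
\[
|\pr{l}{T''(z)[h,k]}|\le\beta M\,\|h\|_{z,M}\|k\|_{z,M}\|l\|_{z,M}.
\]
\end{definition}

\begin{lemma}\label{lem:calculus}
\begin{enumerate}[label=(\roman*)]
\item The gradient of a $\beta$-compatible function is a $\beta$-compatible map.
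\item The sum of a $\beta_1$-compatible map and a $\beta_2$-compatible map is $(\beta_1+\beta_2)$-compatible.
\item Let $f_0,\ldots,f_m$ be $\beta$-compatible, and let $\mathcal L(x,\lambda)=f_0(x)+\sum_i\lambda_if_i(x)$. Then the map
\[
T_0(x,\lambda)=\big(\nabla_x\mathcal L(x,\lambda),-f_1(x),\ldots,-f_m(x)\big)
\]
is $(\beta+3)$-compatible on $\Rpp^{n+m}$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Part (i).} Definition~\ref{def:compatible} gives $|f'''(x)[h,h,h]|\le\beta M\|h\|_{x,M}^3$. A symmetric trilinear form on a Euclidean space attains its norm on the diagonal \cite[Appendix 1]{NN}, so the claim follows.

\textbf{Part (ii).} The norm defined by the sum is at least the norm defined by either summand.

\textbf{Part (iii).} Write $z=(x,\lambda)$, and split vectors as $h=(h_x,h_\lambda)$. The off-diagonal blocks of $T_0'$ cancel in the quadratic form. Hence $\pr{h}{T_0'(z)h}=\mathcal L_{xx}[h_x,h_x]\ge0$; denote this number by $q(h)^2$. We have
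\[
\pr{l}{T_0''[h,k]}=\mathcal L_{xxx}[h_x,k_x,l_x]+\sum_i\Big(h_{\lambda,i}f_i''[k_x,l_x]+k_{\lambda,i}f_i''[h_x,l_x]-l_{\lambda,i}f_i''[h_x,k_x]\Big).
\]
Let $P=M\|h\|_{z,M}\|k\|_{z,M}\|l\|_{z,M}$. The function $\mathcal L(\cdot,\lambda)$ is $\beta$-compatible, so the first term has absolute value at most $\beta P$ by (i). By Cauchy--Schwarz,
\[
\sum_i\big|h_{\lambda,i}f_i''[k_x,l_x]\big|\le\|h/z\|\,q(k)q(l)\le P.
\]
The other two sums are bounded in the same way.
\end{proof}

\section{A cutting-plane method on the logarithmic scale}\label{sec:search}

We begin with a combinatorial problem. An unknown vector $y\in\Z^N$ satisfies $|y_i-y_j|\le\Lambda$ for all $i,j$, where $\Lambda\ge2$ is a given integer. For $p\in\Z^N$ and $j\in[N]$, let
\[
\rk_p(j)=\big|\{i\in[N]:y_i-p_i>y_j-p_j\}\big|.
\]
A \emph{$k$-oracle} takes a nonnegative vector $p\in\Z^N$. It either \emph{accepts}, which ends the whole computation, or returns an index $j$ with $\rk_p(j)\ge k$. Raising the other coordinates of a query cannot increase the rank:
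\begin{equation}\label{eq:rank-monotone}
p\le p'\ \text{ and }\ p_j=p'_j\quad\Longrightarrow\quad\rk_p(j)\ge\rk_{p'}(j).
\end{equation}

\begin{theorem}\label{thm:index}
There is an algorithm that makes any $1$-oracle accept within $(N\log\Lambda)^{O(\log N)}$ calls and bit operations. All its queries satisfy $\|p\|_\infty\le N^{O(1)}\Lambda$.
\end{theorem}

\subsection{The learner}

\begin{subroutine}[\textsc{Learn}]
$\textsc{Learn}(j,Z)$ takes an index $j\in[N]$ and an integer $Z\ge2$, and proceeds in rounds. In each round, it proposes a vector $x\in\{0,\ldots,Z\}^N$ with $x_j=0$. It then receives a \emph{correction}, which is an index $i$ with $i=j$ or $x_i>0$.
\end{subroutine}

\begin{lemma}\label{lem:learn}
$\textsc{Learn}(j,Z)$ can be implemented so that round $t$ takes time $\poly(N,\log Z,t)$, and the following holds for an explicit $J=O(N^6\log(NZ))$. Let $k\ge1$, and let $z\in\{-Z,\ldots,Z\}^N$ have $z_j=0$ and at most $9k/8$ positive entries. If in every round the proposal $x$ and the correction $i$ satisfy
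\begin{equation}\label{eq:valid}
\big|\{l\in[N]:z_l-x_l>z_i-x_i\}\big|\ge k,
\end{equation}
then there are at most $J$ rounds.
\end{lemma}
\begin{proof}
An \emph{expert} is a tuple $e=(i,l,a,b)$ with $i,l\in[N]\setminus\{j\}$, possibly equal, and $a,b\in\{-Z,\ldots,Z\}$. Let $\cE$ be the set of experts, and define
\[
\varphi_e(x)=\max\{a-x_i,\ b-x_l,\ 0\}+\frac{x_i+x_l}{8}.
\]
The learner keeps weights $w_e$, initially equal to $1$. It proposes a minimizer of $\Phi=\sum_ew_e\varphi_e$ among the vectors in $\{0,\ldots,Z\}^N$ with $x_j=0$. Truncating the entries of a vector at $Z$ does not increase any $\varphi_e$. Thus the proposal also minimizes $\Phi$ among all nonnegative integer vectors with $x_j=0$.

On receiving the correction $i$, the learner sets $d=-\chi_i$ if $i\ne j$, and $d=\1-\chi_j$ if $i=j$. It then updates
\[
g_e=\varphi_e(x)-\varphi_e(x+d),\qquad w_e\leftarrow w_e(1+\eta g_e),\qquad\text{where }\eta=\frac1{72N^3}.
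\]
Note that $|g_e|\le1$. Since $x+d\ge0$, the choice of $x$ gives $\sum_ew_eg_e\le0$. The total weight therefore never increases, and $w_e\le|\cE|$ throughout.

\paragraph{The number of rounds.}
Let $V=\{i:z_i>0\}$ and $\nu=|V|$, so that $k\ge8\nu/9$. We assign coefficients to the experts that agree with $z$. Let $c_e=1$ for $e=(i,l,z_i,z_l)$ with $i,l\in V$. Let $c_e=1/N$ for $e=(i,i,z_i,z_i)$ with $i\notin V\cup\{j\}$. Let $c_e=0$ otherwise. Then $\sum_ec_e\le\nu^2+1\le N^2$.

\begin{claim}
In every round, $\sum_ec_eg_e\ge1/(36N)$.
\end{claim}
\begin{proof}
Let $s=z-x$, and let $i$ be the correction. Every index $l$ with $s_l>0$ belongs to $V$.

\emph{Case $i\notin V\cup\{j\}$.} Only the expert $(i,i,z_i,z_i)$ contributes. Since $z_i\le0$ and $x_i\ge1$, its maximum is $0$ at both $x$ and $x+d$. The sum equals $1/(4N)$.

\emph{Case $i\in V$.} The linear terms contribute $\nu/4$. The maximum increases, by $1$, only for the pairs $(i,l)$ and $(l,i)$ with $s_i\ge\max\{s_l,0\}$. There are no such pairs if $s_i<0$. If $s_i\ge0$, then all indices counted in \eqref{eq:valid} lie in $V$. Hence at most $\nu-k\le\nu/9$ indices $l\in V$ have $s_l\le s_i$. The sum is at least $\nu/4-2\nu/9\ge1/36$.

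\emph{Case $i=j$.} By \eqref{eq:valid}, at least $k$ indices $l$ have $s_l\ge1$, and in particular $\nu\ge1$. The maximum decreases by $1$ for at least $k\nu$ pairs in $V\times V$, and it increases for no expert. The linear terms contribute at least $-(\nu^2+1)/4\ge-\nu^2/2$. The sum is at least $8\nu^2/9-\nu^2/2\ge1/3$.
\end{proof}

We have $\ln(1+\eta g_e)\ge\eta g_e-\eta^2$. By the claim, each round increases $\sum_ec_e\ln w_e$ by at least
\[
\frac{\eta}{36N}-\eta^2N^2=\frac1{72^2N^4}.
\]
This sum starts at $0$ and never exceeds $N^2\ln|\cE|$. Thus we can take $J=72^2N^6\lceil\log_2|\cE|\rceil$.

\paragraph{Implementation.}
Fix $i$ and $l$. In each round, $g_e$ is determined by the position of $(a,b)$ relative to $O(1)$ lines of the forms $a=c$, $b=c$ and $a-b=c$, with $c\in\Z$. After $t$ rounds, $w_e$ is therefore constant on each of the $O(t^2)$ cells of an arrangement of such lines. Its values are rationals of length $O(t\log N)$.

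For a given $x$, three more lines make $\varphi_e(x)$ affine in $(a,b)$ on every cell. The sum of an affine function over the integer points of such a cell has a closed form. So $\Phi(x)$ can be evaluated in polynomial time.

Finally, $\psi(x)=\max\{a-x_i,b-x_l,-x_j\}$ is L-convex. Indeed, $\psi(x+\1)=\psi(x)-1$, while $\psi(x\wedge x')=\max\{\psi(x),\psi(x')\}$ and $\psi(x\vee x')\le\min\{\psi(x),\psi(x')\}$. Hence $\Phi$ is L$^\natural$-convex, and Fact~\ref{fact:Lconvex} finds the proposal.
\end{proof}

\subsection{Amplifying the rank}

\begin{lemma}\label{lem:amplify}
Let $p\ge0$ be a query, let $Z=\Lambda+\|p\|_\infty$, and let $J$ be as in Lemma~\ref{lem:learn}. A call to a $(\lfloor9k/8\rfloor+1)$-oracle at $p$ can be implemented by at most $NJ+1$ calls to a $k$-oracle and $\poly(N,\log Z)$ bit operations. The new queries $p'$ satisfy $\Lambda+\|p'\|_\infty\le2Z$.
\end{lemma}
\begin{proof}
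Start $\textsc{Learn}(j,Z)$ for every $j\in[N]$, and let $x^{(j)}$ denote its current proposal. Repeat the following steps.
\begin{enumerate}[label=(\arabic*)]
\item Call the $k$-oracle at $p'=p+\max_jx^{(j)}$, where the maximum is entrywise. If it accepts, we are done. Otherwise, let $i$ be its answer.
\item If $p'_i=p_i$, set $j=i$. Otherwise, choose $j$ with $x^{(j)}_i=p'_i-p_i$.
\item Pass $i$ to learner $j$. If this is its $(J+1)$st correction, return $j$.
\end{enumerate}
Step (2) ensures that $i=j$ or $x_i^{(j)}>0$, so $i$ is a correction for learner $j$. In both cases, $p+x^{(j)}\le p'$, with equality in coordinate $i$. By \eqref{eq:rank-monotone}, we get $\rk_{p+x^{(j)}}(i)\ge k$. This is condition \eqref{eq:valid} for the vector
\[
z^{(j)}=(y-p)-(y_j-p_j)\1\in\{-Z,\ldots,Z\}^N.
\]
This vector has exactly $\rk_p(j)$ positive entries. By Lemma~\ref{lem:learn}, the returned index satisfies $\rk_p(j)>9k/8$. Every call corrects one learner, so there are at most $NJ+1$ calls.
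\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Apply Lemma~\ref{lem:amplify} recursively $\ell=\lceil\log_{9/8}N\rceil$ times. This gives a $k$-oracle with $k\ge N$, which we call at $p=0$. No index has rank $N$ or more, so the call can end only through an acceptance of the $1$-oracle. On all levels, $Z\le2^\ell\Lambda=N^{O(1)}\Lambda$. The recursion has depth $O(\log N)$ and branching $\poly(N,\log\Lambda)$.
\end{proof}

\subsection{From hyperplanes to indices}

\begin{proposition}\label{prop:search}
Let $z^\star\in[2^{-D},2^D]^n$ be unknown, and let $\varepsilon\in(0,1]$. Suppose that an oracle, given $u\in\Rpp^n$, either accepts or returns $g\ne0$ with
\begin{equation}\label{eq:deep}
\pr{g}{z^\star-u}\ge\varepsilon\|g\circ u\|_1.
\end{equation}
Then the oracle can be made to accept within $(n\log D)^{O(\log n)}\log(2/\varepsilon)$ calls and operations. All queries lie in $[2^{-\Delta},2^\Delta]^n$ for $\Delta=n^{O(1)}D$.
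\end{proposition}
\begin{proof}
Let $N=n+1$, index the coordinates by $0,\ldots,n$, and put $\bar z=(1,z^\star)$. We implement a $1$-oracle for the vector with entries $y_i=\lfloor\log_2\bar z_i\rfloor$, and apply Theorem~\ref{thm:index} with $\Lambda=2D$.

Given $p$, let $w$ be the positive multiple of $\bar z/2^p$ with $\|w\|_\infty=1$. If $\rk_p(j)=0$, then $w_j\ge1/2$. So it suffices to find $j$ such that $w$ is not in the box
\[
C_j=\{x\in[0,1]^N:x_j\ge1/2\}.
\]
For each $j$, run the procedure of Fact~\ref{fact:simplices} on $C_j$ with parameter $\varepsilon'=\varepsilon/(6N)$. As long as none of them has given up, let $x^{(j)}$ be their proposals, and let $x=\sum_jx^{(j)}\in[1/2,N]^N$. Query the point $u$ for which $(1,u)$ is a multiple of $x\circ2^p$. If the oracle accepts, so do we.

Otherwise, let $\gamma=\|g\circ u\|_1$ and $\bar g=(\pr{g}{u}+\varepsilon\gamma,\,-g)$. Then $\pr{\bar g}{\bar z}\le0$ by \eqref{eq:deep}. Also, $\pr{\bar g}{(1,u)}=\varepsilon\gamma$ and $\|\bar g\circ(1,u)\|_1\le3\gamma$. Hence $a=\bar g\circ2^p$ satisfies
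\[
\pr{a}{w}\le0\qquad\text{and}\qquad\pr{a}{x}\ge\frac\varepsilon3\|a\circ x\|_1\ge\frac\varepsilon6\|a\|_1.
\]
Choose $j$ with $\pr{a}{x^{(j)}}\ge\varepsilon'\|a\|_1$, and pass $a$ to procedure $j$. Every $x'$ with $\|x'-w\|_\infty\le\varepsilon'$ satisfies $\pr{a}{x'}\le\pr{a}{x^{(j)}}$.

If $w\in C_j$, then these points $x'$ include a cube of side $\varepsilon'$ in $C_j$, and procedure $j$ cannot give up. Some procedure does give up after $\poly(N)\log(2/\varepsilon)$ calls, and we return its index.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Consider the set $\{(z',z''):z'-z''\in\mathcal K\}$. It contains the box of relative radius $\varepsilon/3$ around the positive vector $(\max\{z^\star,0\}+|z^\star|,\ \max\{-z^\star,0\}+|z^\star|)$. We may therefore assume that $z^\star>0$.

We accept a query $u$ if $u\in\mathcal K$. Otherwise, the separation oracle gives $g\ne0$ with $\pr{g}{z-u}\ge0$ for all $z\in\mathcal K$. Thus $\pr{g}{z^\star-u}\ge\varepsilon\|g\circ z^\star\|_1$. The nonzero vector $g'=g-\frac\varepsilon2|g|$ then satisfies
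\[
\pr{g'}{z^\star-u}\ge\frac\varepsilon2\|g\circ u\|_1\ge\frac\varepsilon3\|g'\circ u\|_1,
\]
and Proposition~\ref{prop:search} applies.
\end{proof}

\section{Following the proximal path}\label{sec:local}

In this section, $T\colon\Rpp^N\to\R^N$ is a $\beta$-compatible map with a zero $z^\star$, and $u\in\Rpp^N$ is a query. We rescale around $u$ by setting
\[
S(\xi)=u\circ T\big(u\circ(\1+\xi)\big),\qquad\xi^\star=z^\star/u-\1.
\]
The map $S$ is monotone on $\{\xi:\xi>-\1\}$, and $S(\xi^\star)=0$. We also let
\[
\Ball=\{\xi:\|\xi\|\le1/2\},\qquad B=8\beta,\qquad r=\frac{2^{-25}}{NB}.
\]

\begin{proposition}\label{prop:local}
Suppose we are given an integer $H$ with
\[
2^H\ge\max\Big\{1/r,\ \|\xi^\star\|,\ \|S(0)\|,\ \max_{\xi\in\Ball}\|S'(\xi)\|\Big\}.
\]
Using $O(N\log^3H)$ Newton steps, we can find one of the following:
\begin{enumerate}[label=(\roman*)]
\item a point $z\in\Rpp^N$ with $\|z\circ T(z)\|\le2^{-H}$;
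\item a vector $g\ne0$ that satisfies \eqref{eq:deep} with $\varepsilon=r/(8N)$.
\end{enumerate}
The map $S$ and its Jacobian are evaluated only on $\Ball$, and the values of $S$ may have error $2^{-9H}$.
\end{proposition}

For $t\in\R$, define
\[
F_t(\xi)=\xi+e^tS(\xi),\qquad\|h\|_\xi^2=\pr{h}{F_t'(\xi)h}\ge\|h\|^2.
\]
The value of $t$ in the \emph{local norm} $\|\cdot\|_\xi$ will be clear from the context. Since $S$ is monotone,
\begin{equation}\label{eq:strong}
\|\xi-\zeta\|\le\|F_t(\xi)-F_t(\zeta)\|.
\end{equation}
For $\xi\in\Ball$, we have $\|h/(\1+\xi)\|\le2\|h\|$. Definition~\ref{def:map} with $M=e^{-t}$ therefore gives
\begin{equation}\label{eq:sc}
|\pr{l}{F_t''(\xi)[h,k]}|\le B\,\|h\|_\xi\|k\|_\xi\|l\|_\xi\qquad\forall\xi\in\Ball.
\end{equation}

\subsection{Newton steps}
The next lemma is the usual local analysis for self-concordant operators; compare \cite{NN}.

\begin{lemma}\label{lem:newton}
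Let $F=F_t$, and let $\zeta,\xi\in\Ball$ with $F(\zeta)=0$. Put $h=\xi-\zeta$ and $a=\|h\|_\zeta$.
\begin{enumerate}[label=(\roman*)]
\item $\pr{F(\xi)}{h}\ge a^2/(1+Ba/2)$.
\item If $Ba\le1/2$ and $\xi^+=\xi-F'(\xi)^{-1}(F(\xi)+w)$, then $\|\xi^+-\zeta\|_\zeta\le3Ba^2+2\|w\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\|\cdot\|_\theta$ for the local norm at $\zeta+\theta h$. By \eqref{eq:sc}, every $k\ne0$ satisfies
\[
\Big|\frac{d}{d\theta}\ln\|k\|_\theta\Big|\le\frac B2\|h\|_\theta.
\]
For $h\ne0$, this gives $\big|\frac{d}{d\theta}\|h\|_\theta^{-1}\big|\le B/2$. Hence
\[
\pr{F(\xi)}{h}=\int_0^1\|h\|_\theta^2\,d\theta\ge\int_0^1\Big(\frac1a+\frac{B\theta}2\Big)^{-2}d\theta=\frac{a^2}{1+Ba/2},
\]
which proves (i).

If $Ba\le1/2$, then $\|h\|_\theta\le4a/3$ for $\theta\in[0,1]$. All the norms $\|\cdot\|_\theta$ are then within a factor $e^{1/3}<\sqrt2$ of $\|\cdot\|_\zeta$. For $l=\xi^+-\zeta$, Taylor's formula gives
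\[
F'(\xi)l=\int_0^1\theta\,F''(\zeta+\theta h)[h,h]\,d\theta-w.
\]
Taking the inner product with $l$, we get $\frac12\|l\|_\zeta^2\le\|l\|_\xi^2\le(\sqrt2Ba^2+\|w\|)\|l\|_\zeta$. This proves (ii).
\end{proof}

\subsection{The path is almost constant}

The \emph{proximal path} $\xi(t)$ is defined by $F_t(\xi(t))=0$. It exists for very negative $t$, by the implicit function theorem at $e^t=0$. Since $F_t'$ is invertible, it continues as long as it stays in the interior of $\Ball$. We use a dot for derivatives in $t$, and let
\[
R=F_t'(\xi(t))^{-1},\qquad v=\dot\xi=R\xi,\qquad s=\|v\|_\xi.
\]
For every $w$, we have $\|Rw\|^2\le\|Rw\|_\xi^2=\pr{Rw}{w}$, and the same holds for $R^\top$. This implies
\begin{equation}\label{eq:resolvent}
\|Rw\|_\xi\le\|w\|,\qquad\|R^\top w\|_\xi\le\|w\|,\qquad\|2R-I\|\le1,\qquad\pr{w}{(I-R)w}\ge\|(I-R)w\|^2.
\end{equation}
In particular, $\|v\|\le s\le\|\xi\|$ and $s^2=\pr{v}{\xi}$. Thus $\|\xi(t)\|$ is nondecreasing, and it at most doubles when $t$ grows by $\ln2$.

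For $k\in\Z$, let $t_k=k\ln2$, $\xi_k=\xi(t_k)$ and $I_k=[t_k,t_{k+1}]$. Set $k_0=-6H$. By \eqref{eq:strong}, $\|\xi(t)\|\le e^t\|S(0)\|$, so $\xi_{k_0}$ exists and has norm at most $2^{-5H}<r/2$. Let $k_1$ be the least $k\le H$ with $\|\xi_k\|\ge r/2$, and let $k_1=H$ if there is none. On $[t_{k_0},t_{k_1}]$, the path exists and satisfies
\begin{equation}\label{eq:speed}
\|v\|\le s\le\|\xi\|\le r,\qquad s^2\le r\|v\|.
\end{equation}

\begin{lemma}\label{lem:constant}
There is a set $\Sigma\subseteq\{k_0,\ldots,k_1\}$ with $k_0,k_1\in\Sigma$ and $|\Sigma|=O(N)$ such that
\[
\|\xi_{k+1}-\xi_k\|\le2r\cdot2^{-d_k/4}\qquad\text{for }k_0\le k<k_1,
\]
where $d_k$ is the distance from $\{k,k+1\}$ to $\Sigma$.
\end{lemma}
\begin{proof}
Put $U=2R-I$ and $Q=R-R^2=(I-U^2)/4$. Then $\|U\|\le1$ and $\|Q\|\le1/2$. The matrix $Q$ measures how far $R$ is from a projection. We show that the path barely moves where $Q$ is small, and that $Q$ is small most of the time.

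Along the path, the derivative of $F_t'$ is $F_t'-I+F_t''[v,\cdot]$. It follows that
\begin{equation}\label{eq:ode}
\dot R=-Q+E,\qquad\dot v=Uv+E\xi,\qquad\text{where }E=-R\,F_t''[v,\cdot]\,R.
\end{equation}
Note that $E\xi=-RF_t''[v,v]$. From \eqref{eq:sc}, \eqref{eq:resolvent} and \eqref{eq:speed}, we obtain
\begin{equation}\label{eq:error}
\|E\|\le Bs\le Br,\qquad\|E\xi\|\le Bs^2\le Br\|v\|.
\end{equation}

Call $I_k$, for $k_0\le k<k_1$, \emph{critical} if $\|Q\|>1/24$ somewhere on it. Let $b$ be the number of critical intervals. Let $\Sigma$ consist of $k_0$, $k_1$, and the integers $k$ and $k+1$ for each critical $I_k$. Then $|\Sigma|\le2b+2$.

\begin{claim}\label{cl:decay}
For $k_0\le k<k_1$, we have $\int_{I_k}\|v\|\,dt\le2r\cdot2^{-d_k/4}$ and $\int_{I_k}s\,dt\le2r\cdot2^{-d_k/8}$.
\end{claim}
\begin{proof}
If $d_k=0$, use \eqref{eq:speed}. Otherwise, let $d=d_k$. Then $\|Q\|\le1/24$ on all of $I=[t_{k-d},t_{k+1+d}]$. Consider $\psi=\pr{v}{Uv}$, which satisfies $|\psi|\le\|v\|^2\le r^2$. By \eqref{eq:ode} and \eqref{eq:error}, on $I$ we have
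\begin{align*}
\dot\psi&=\|Uv\|^2+\pr{v}{U^2v}-2\pr{v}{Qv}+\pr{E\xi}{Uv}+\pr{v}{UE\xi}+2\pr{v}{Ev}\\
&\ge\big(1-6\|Q\|-4Br\big)\|v\|^2\ \ge\ \tfrac12\|v\|^2\ \ge\ \tfrac12|\psi|.
\end{align*}
So a positive value of $\psi$ grows at exponential rate at least $1/2$ forwards in time. A negative value grows in absolute value at the same rate backwards in time. Since $|\psi|\le r^2$ at both ends of $I$, we get $|\psi|\le r^22^{-d/2}$ on $I_k$. Therefore
\[
\int_{I_k}\|v\|^2\,dt\le2\big(\psi(t_{k+1})-\psi(t_k)\big)\le4r^22^{-d/2}.
\]
Both bounds now follow by Cauchy--Schwarz, using $s^2\le r\|v\|$ for the second.
\end{proof}

The first bound in the claim gives the inequality in the lemma. It remains to show that $b=O(N)$.

Applying the last inequality of \eqref{eq:resolvent} to the columns of $R$ gives $\tr(R^\top Q)\ge\|Q\|_F^2\ge\|Q\|^2$. Hence
\[
\frac{d}{dt}\|R\|_F^2\le-2\|Q\|^2+2NBs.
\]
Since $0\le\|R\|_F^2\le N$, integration over $[t_{k_0},t_{k_1}]$ yields
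\begin{equation}\label{eq:budget}
\int\|Q\|^2\,dt\le\frac N2+NB\int s\,dt.
\end{equation}
We bound both sides in terms of $b$.

For the left side, $\|\dot Q\|\le\|\dot U\|/2=\|\dot R\|\le1$. So every critical interval contains a subinterval of length $1/48$ on which $\|Q\|\ge1/48$. The left side is thus at least $48^{-3}b\ge2^{-17}b$.

For the right side, each value of $d_k$ occurs for at most $2|\Sigma|$ indices $k$. By Claim~\ref{cl:decay},
\[
\int s\,dt\le8r(b+1)\sum_{d\ge0}2^{-d/8}\le100r(b+1).
\]
As $100NBr\le2^{-18}$, inequality \eqref{eq:budget} gives $2^{-17}b\le N/2+2^{-18}(b+1)$. We conclude that $b\le2^{17}N+1$.
\end{proof}

Let $\delta(k)$ be the distance from $k$ to $\Sigma$. We next show that the path can be followed with steps proportional to $\delta(k)$.

\begin{lemma}\label{lem:jump}
Let $k_0\le k<k_1$, and let $j$ be an integer with $1\le j\le\max\{1,\delta(k)/10\}$. Then $k+j\le k_1$. Moreover, $\|\xi_k-\xi_{k+j}\|_{\xi_{k+j}}\le2r$ in the local norm for $t=t_{k+j}$.
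\end{lemma}
\begin{proof}
The first assertion holds because $k_1\in\Sigma$. Let $h=\xi_k-\xi_{k+j}$. If $j=1$, then $\|h\|\le r$ by \eqref{eq:speed}. Otherwise, $d_{k'}\ge9j$ for $k\le k'<k+j$, and Lemma~\ref{lem:constant} gives $\|h\|\le2rj\,2^{-9j/4}$. In both cases, $2^j\|h\|\le2r$.

Let $a=\|h\|_{\xi_{k+j}}$. Since $F_{t_{k+j}}(\xi_k)=(1-2^j)\xi_k$, Lemma~\ref{lem:newton}(i) shows that
\[
\frac{a^2}{1+Ba/2}\le2^jr\|h\|\le2r^2.
\]
As $Br<1$, this implies $a\le2r$.
\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $\tau=2^{-5H}$. For $k\le H$, the values of $F_{t_k}$ are available with error at most $\eta=2^{-8H}$, and $\|F_{t_k}'\|\le2^{2H+1}$ on $\Ball$. The algorithm maintains a pair $(k,\xi)$ with
\begin{equation}\label{eq:invariant}
k_0\le k\le H,\qquad\|\xi\|\le2r,\qquad\|F_{t_k}(\xi)\|\le\tau.
\end{equation}
It starts from $(k_0,0)$, and stops as soon as $k=H$ or $\|\xi\|\ge r/4$.

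An iteration makes one \emph{trial} for each $j\in\{1,2,4,\ldots\}$ with $k+j\le H$. The trial runs $\lceil\log_2(8H)\rceil$ Newton steps for $F_{t_{k+j}}$ from $\xi$, and is abandoned if an iterate leaves $\Ball$. It \emph{succeeds} if the last iterate has norm at most $2r$ and computed residual at most $\tau/2$. The algorithm moves to the result of the successful trial with the largest $j$. This preserves \eqref{eq:invariant}.

\paragraph{The iterates stay near the path.}
Suppose that the algorithm does not stop at $(k,\xi)$. We claim that $k<k_1$. Otherwise $k_1<H$, so $\zeta=\xi_{k_1}$ has norm in $[r/2,r]$. Put $\alpha=2^{k_1-k}\le1$ and $w=F_{t_k}(\xi)$. By monotonicity,
\begin{align*}
0\le2^{k_1}\pr{S(\xi)-S(\zeta)}{\xi-\zeta}&=\pr{\zeta-\alpha\xi+\alpha w}{\xi-\zeta}\\
&\le-\big(\|\zeta\|-\alpha\|\xi\|\big)\big(\|\zeta\|-\|\xi\|\big)+2r\tau\le-\frac{r^2}{16}+2r\tau<0,
\end{align*}
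a contradiction. Thus $k<k_1$, and \eqref{eq:strong} gives $\|\xi-\xi_k\|\le\tau$.

\paragraph{The number of iterations.}
Consider a trial with $j\le\max\{1,\delta(k)/10\}$. By Lemma~\ref{lem:jump}, the distance from $\xi$ to $\xi_{k+j}$ in the local norm at $\xi_{k+j}$ is at most $2r+2^{H+1}\tau\le3r$. By Lemma~\ref{lem:newton}(ii), each Newton step replaces such a distance $a$ by at most $\max\{6Ba^2,4\eta\}$. The iterates therefore remain in $\Ball$, and the last one is within $4\eta$ of $\xi_{k+j}$. Its norm is at most $2r$, and its computed residual is at most $2^{2H+3}\eta+\eta\le\tau/2$. So the trial succeeds.

Every iteration thus increases $k$ by at least $\max\{1,\delta(k)/20\}$. Between two consecutive elements of $\Sigma$, the distance to the left one grows geometrically until the midpoint. After that, the distance to the right one shrinks geometrically. This gives $O(|\Sigma|\log H)=O(N\log H)$ iterations, each with $O(\log^2H)$ Newton steps.

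\paragraph{The output.}
Let $w=F_{t_k}(\xi)$ for the final pair, so that $S(\xi)=2^{-k}(w-\xi)$. If $k=H$, we return $z=u\circ(\1+\xi)$. Then
\[
\|z\circ T(z)\|\le2\|S(\xi)\|\le2^{1-H}(\tau+2r)\le2^{-H}.
\]
Otherwise $\|\xi\|\ge r/4$, and we return $g=\xi/u$. Monotonicity and $S(\xi^\star)=0$ give $\pr{w-\xi}{\xi-\xi^\star}\ge0$. Consequently,
\[
\pr{g}{z^\star-u}=\pr{\xi}{\xi^\star}\ge\|\xi\|^2-2^{H+1}\tau\ge\frac12\|\xi\|^2\ge\frac r8\|\xi\|\ge\frac{r}{8N}\|g\circ u\|_1.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We first combine the two components for an arbitrary compatible map.

\begin{theorem}\label{thm:map}
Let $T\colon\Rpp^N\to\R^N$ be a $\beta$-compatible map with a zero in $[2^{-D},2^D]^N$. Suppose that $\|T\|$ and $\|T'\|$ are at most $2^{D\Delta}$ on $[2^{-\Delta},2^\Delta]^N$ for every $\Delta\ge1$. Then a point $z\in\Rpp^N$ with $\|z\circ T(z)\|\le2^{-D}$ can be found using $(N\log(\beta D))^{O(\log N)}$ operations and evaluations. The values of $T$ are needed only on $[2^{-K},2^K]^N$ and with error $2^{-K}$, where $K=\poly(N,D,\log\beta)$.
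\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:search} with $\varepsilon=r/(8N)$. We answer its queries by Proposition~\ref{prop:local}, and treat outcome (i) as acceptance. All queries lie in $[2^{-\Delta},2^\Delta]^N$ with $\Delta=N^{O(1)}D$. The growth assumption therefore lets us use a single value $H\ge D$ with $H=O(D\Delta+\log(N\beta))$ for all of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Add the $n$ constraints $x_j-2^D\le0$ to the list of the $f_i$. There are now $N'=2n+m$ variables and multipliers $z=(x,\lambda)$. With $\mathcal L$ and $T_0$ as in Lemma~\ref{lem:calculus}(iii), define
\[
T(z)=T_0(z)+\mu(z-\1/z).
\]
The parameter $\mu\in(0,1]$ is fixed below, and will satisfy $\log(1/\mu)=O(D^2)$. The second summand is the gradient of the $2$-compatible function $\mu\sum_i(z_i^2/2-\ln z_i)$. Hence $T$ is $(\beta+5)$-compatible by Lemma~\ref{lem:calculus}.

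\paragraph{The map has a zero.}
Let $\kappa=\|T_0(\1)\|/\mu$ and $A=\kappa^2+3$. Apply Brouwer's theorem to the projection of $z-T(z)$ onto the box $[1/A,A]^{N'}$. We obtain a point $z$ of the box with $\pr{T(z)}{\bar z-z}\ge0$ for all $\bar z$ in the box. Taking $\bar z=\1$ and using the monotonicity of $T_0$, we get
\[
\sum_i(z_i-1)^2\Big(1+\frac1{z_i}\Big)\le\kappa\|z-\1\|.
\]
This gives $\|z-\1\|\le\kappa$, and then $z_i+1/z_i\le\kappa^2+2$ for all $i$. So $z$ is interior to the box, and $T(z)=0$. This argument does not use the feasibility of \eqref{CP}.

Since $A=2^{O(D^2)}$, Theorem~\ref{thm:map} applies with $O(D^2)$ in place of $D$. Within the stated bounds, it returns $z=(x,\lambda)$ with $\|z\circ T(z)\|\le\mu$. We output $x$.

\paragraph{The quality of the output.}
We have $z\circ T_0(z)=\mu(\alpha-z\circ z)$ for some $\alpha\in[0,2]^{N'}$. In particular, every constraint, including the added ones, satisfies
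\begin{equation}\label{eq:violation}
f_i(x)\le\mu\lambda_i\le\sigma,\qquad\text{where }\sigma=\mu\|\lambda\|.
\end{equation}
Let $\bar x$ be an optimal solution of \eqref{CP}. By convexity,
\begin{align}
v^\star\ge\mathcal L(\bar x,\lambda)&\ge\mathcal L(x,\lambda)+\pr{\nabla_x\mathcal L(x,\lambda)}{\bar x-x}\notag\\
&\ge f_0(x)+\mu\big(\|\lambda\|^2+\|x\|^2-\pr{x}{\bar x}-2N'\big)\notag\\
&\ge f_0(x)+\sigma^2/\mu-\mu\big(n4^D+2N'\big).\label{eq:gap}
\end{align}
Since $f_0$ is $D$-bounded, $v^\star\le2^{D^2}$. By \eqref{eq:violation}, $0<x_j\le2^D+\sigma$ for all $j$. The tangent to $f_0$ at $\1$ then gives $f_0(x)\ge-2^D-n2^D(2^D+\sigma)$. Substituting into \eqref{eq:gap}, we obtain
\[
\sigma^2\le\mu\Gamma(1+\sigma)
\]
for an explicit $\Gamma=2^{O(D^2)}$ that does not depend on $\mu$. We may assume that $\Gamma\ge n4^D+2N'$.

Choose $\mu=2^{-2D-1}/\Gamma$. Then $\sigma\le2^{-D}$, so \eqref{eq:violation} gives the bounds on the constraints. Finally, \eqref{eq:gap} gives $f_0(x)\le v^\star+\mu\Gamma\le v^\star+2^{-D}$.
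\end{proof}

\section{Deciding feasibility exactly}\label{sec:exact}

We need two further standard facts. The first combines quantifier elimination \cite[Chapter 14]{BPR} with Cauchy's bound on the roots of a polynomial.

\begin{fact}\label{fact:qe}
Let $Y\subseteq\R^k$ be defined by a Boolean combination of polynomial inequalities of degree at most $d\ge2$, with integer coefficients of length at most $\tau$. Let $X\subseteq\R$ be the projection of $Y$ to one coordinate. Then every nonzero boundary point of $X$ has absolute value between $2^{-\tau d^{O(k)}}$ and $2^{\tau d^{O(k)}}$.
\end{fact}

The second comes from the arithmetic-geometric mean method \cite{Brent}, \cite[Chapter 7]{BB}. That method takes $O(\log K)$ square roots. Each is computed by a binary search for its exponent, followed by $O(\log K)$ Newton steps.

\begin{fact}\label{fact:log}
For $a\in[2^{-K},2^K]$, the number $\ln a$ can be approximated within $2^{-K}$ in $\poly(\log K)$ real RAM operations.
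\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
In both parts, we construct $O(1)$-compatible constraints in $\poly(L)$ positive variables, and choose $D=2^{\poly(L)}$ large enough that they are $D$-bounded. With $\varepsilon=2^{-D}$, the construction will have two properties.
\begin{enumerate}[label=(\alph*)]
\item If the input is feasible, then so is the resulting instance of \eqref{CP}.
\item If some positive point violates no constraint by more than $3\varepsilon$, then the input is feasible.
\end{enumerate}
We run the algorithm of Theorem~\ref{thm:main} with $f_0=0$, and evaluate the constraints at its output with error at most $\varepsilon$. We report feasibility exactly when all computed values are at most $2\varepsilon$. This answer is correct by (a) and (b). The number of operations is $\poly(L)^{O(\log L)}=2^{O(\log^2L)}$.

\paragraph{Part (i).}
Substituting a common power for the variables, we may assume that the exponents are integers of absolute value at most $2^{\poly(L)}$. Let $P_i(w)$ denote the left side of the $i$th inequality.

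Apply Fact~\ref{fact:qe} to the set of $\theta\ge1$ for which there is a solution in $[1/\theta,\theta]^n$. It gives an integer $\rho=2^{\poly(L)}$ such that a feasible input has a solution in $[2^{-\rho},2^\rho]^n$. If the input is infeasible, then $\max_iP_i(w)-1$ has a positive minimum on the compact box $[2^{-4\rho},2^{4\rho}]^n$. A second application of Fact~\ref{fact:qe} bounds this minimum from below by an explicit $\gamma=2^{-2^{\poly(L)}}$.

We use variables $v_j$ and $t_{ik}$, where $v_j$ stands for $\ln w_j+\rho+1$. The constraints are
\[
1\le v_j\le2\rho+1,\qquad\ln c_{ik}+\sum_ja_{ikj}(v_j-\rho-1)-\ln t_{ik}\le0,\qquad\sum_kt_{ik}\le1.
\]
For (a), take a solution in $[2^{-\rho},2^\rho]^n$, and let $t_{ik}$ be the value of the $k$th term of $P_i$. All variables then lie in $[2^{-D},2^D]$. For (b), the corresponding $w$ lies in $[2^{-4\rho},2^{4\rho}]^n$ and satisfies
\[
P_i(w)\le e^{3\varepsilon}(1+3\varepsilon)<1+\gamma\qquad\forall i.
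\]
So the input is feasible.

The gradients and Hessians of these constraints are rational functions with rational coefficients. Logarithms occur only in the values, and Fact~\ref{fact:log} supplies them to the accuracy required by Theorem~\ref{thm:main}.

\paragraph{Part (ii).}
As before, Fact~\ref{fact:qe} gives $\rho=2^{\poly(L)}$ and $\gamma=2^{-2^{\poly(L)}}$ with the following properties. A feasible input has a solution with $\|x\|_\infty\le2^\rho$. For an infeasible input, every $x$ with $\|x\|_\infty\le2^\rho+1$ violates some inequality by at least $\gamma$.

We use variables $v_j=x_j+2^\rho+1$, $s_{ik}$ and $t_i$. The constraints are $1\le v_j\le2^{\rho+1}+1$ and
\[
\pm(A_ix+b_i)_k\le s_{ik},\qquad\sum_k\frac{s_{ik}^2}{t_i}\le t_i,\qquad t_i\le\pr{c_i}{x}+d_i+\frac\gamma2.
\]
Each $A_i$ has at most $L$ rows. For (a), take $s_{ik}=|(A_ix+b_i)_k|+\gamma/(2L)$ and $t_i=\|A_ix+b_i\|+\gamma/2$. For (b), note that $\sum_ks_{ik}^2\le t_i^2+3\varepsilon t_i\le(t_i+3\varepsilon)^2$. Hence
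\[
\|A_ix+b_i\|\le\pr{c_i}{x}+d_i+\frac\gamma2+3(L+2)\varepsilon<\pr{c_i}{x}+d_i+\gamma\qquad\forall i.
\]
Since also $\|x\|_\infty\le2^\rho+1$, the input is feasible.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ABGJ} X.~Allamigeon, P.~Benchimol, S.~Gaubert, and M.~Joswig. Log-barrier interior point methods are not strongly polynomial. \emph{SIAM J. Appl. Algebra Geom.}, 2, 2018.

\bibitem{ADLNV} X.~Allamigeon, D.~Dadush, G.~Loho, B.~Natura, and L.~A. V\'egh. Interior point methods are not worse than Simplex. In \emph{FOCS}, 2022.

\bibitem{ABKM} E.~Allender, P.~B\"urgisser, J.~Kjeldgaard-Pedersen, and P.~B. Miltersen. On the complexity of numerical analysis. \emph{SIAM J. Comput.}, 38, 2009.

\bibitem{BPR} S.~Basu, R.~Pollack, and M.-F. Roy. \emph{Algorithms in Real Algebraic Geometry}. Springer, second edition, 2006.

\bibitem{BN} A.~Ben-Tal and A.~Nemirovski. On polyhedral approximations of the second-order cone. \emph{Math. Oper. Res.}, 26, 2001.

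\bibitem{BB} J.~M. Borwein and P.~B. Borwein. \emph{Pi and the AGM}. Wiley, 1987.

\bibitem{Brent} R.~P. Brent. Fast multiple-precision evaluation of elementary functions. \emph{J. ACM}, 23, 1976.

\bibitem{CLY} X.~Chen, Y.~Li, and M.~Yannakakis. Computing a fixed point of contraction maps in polynomial queries. In \emph{STOC}, 2024.

\bibitem{DKNOV} D.~Dadush, Z.~K. Koh, B.~Natura, N.~Olver, and L.~A. V\'egh. Solving classes of linear programs with strongly polynomial straight line complexity in strongly polynomial time. arXiv:2610.26073, 2026.

\bibitem{HJRT} D.~den Hertog, F.~Jarre, C.~Roos, and T.~Terlaky. A sufficient condition for self-concordance, with application to some classes of structured convex programming problems. \emph{Math. Program.}, 69, 1995.

\bibitem{EY} K.~Etessami and M.~Yannakakis. Recursive Markov chains, stochastic grammars, and monotone systems of nonlinear equations. \emph{J. ACM}, 56, 2009.

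\bibitem{Fearnley} J.~Fearnley. How OpenAI solved the $L_\infty$-norm contraction problem in polynomial time. arXiv:2612.02217, 2026.

\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{LTF} Y.~Li, J.~Tang, and C.~Fang. Strongly polynomial linear programming in $O(nm^2+m^{50})$ operations. arXiv:2612.15390, 2026.

\bibitem{Meiburg} A.~Meiburg. $\exists\R\subseteq\mathsf{CH}$. arXiv:2610.10514, 2026.

\bibitem{Murota} K.~Murota. \emph{Discrete Convex Analysis}. SIAM, 2003.

\bibitem{NN} Y.~Nesterov and A.~Nemirovskii. \emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.

\bibitem{OpenAI-MPG} OpenAI. Deterministic quasipolynomial-time mean-payoff games. Preprint, 2026.

\bibitem{OpenAI-LP} OpenAI. Strongly polynomial linear programming. Preprint, 2026.

\bibitem{Smale} S.~Smale. Mathematical problems for the next century. \emph{Math. Intelligencer}, 20, 1998.

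\bibitem{SF} A.~Soleymani and G.~Farina. A quasipolynomial algorithm for $\ell_\infty$ contractions. arXiv:2610.30122, 2026.

\bibitem{TV} S.~P. Tarasov and M.~N. Vyalyi. Semidefinite programming and arithmetic circuit evaluation. \emph{Discrete Appl. Math.}, 156, 2008.

\bibitem{Tiwari} P.~Tiwari. A problem that is easier to solve on the unit-cost algebraic RAM. \emph{J. Complexity}, 8, 1992.

\bibitem{VY} S.~A. Vavasis and Y.~Ye. A primal-dual interior point method whose running time depends only on the constraint matrix. \emph{Math. Program.}, 74, 1996.

\bibitem{YL} B.~Yamnitsky and L.~A. Levin. An old linear programming algorithm runs in polynomial time. In \emph{FOCS}, 1982.

\end{thebibliography}
\end{document}
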